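# The derived Hecke algebra of $\mathrm{GL}_n$ over CM fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Venkatesh predicted that the derived Hecke algebra acts on cuspidal $p$-adic cohomology through the exterior algebra on the dual of an adjoint Selmer group, and generates it freely from the lowest degree. We prove this, together with his reciprocity law, for $\mathrm{GL}_n$ over CM fields, under Taylor–Wiles and genericity hypotheses and a condition on the places above $p$. The main step is to remove the nilpotent ideal from local–global compatibility for torsion classes.

## 1. Results

### Notation

Let $F$ be a totally imaginary CM field with complex conjugation $c$, and let $n\ge2$. Put
$$f=[F^+:\mathbb Q],\qquad d=n^2f,\qquad q_0=fn(n-1)/2,\qquad \ell_0=nf-1.$$
Fix a prime $p$, an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$, and a large finite extension $E/\mathbb Q_p$ with integers $\mathcal O$ and residue field $k$. Normalizations follow [ACC], and $\omega$ is the cyclotomic character. Throughout we assume:

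**(F)** $F$ contains an imaginary quadratic field $F_0$ in which $p$ splits, and $[F^+_{\bar v}:\mathbb Q_p]\le f/2$ for every place $\bar v\mid p$ of $F^+$.

If $F^+/\mathbb Q$ is Galois, the inequality just says that $F^+$ has more than one place above $p$.

Let $K=\prod K_w\subset \mathrm{GL}_n(\widehat{\mathcal O}_F)$ be open, and contained in the principal congruence subgroup of some odd prime level other than $p$. The locally symmetric space $X_K$ has dimension $d-1$. Let $S$ be a finite $c$-stable set of finite places, containing those above $p$ and those where $K_w$ is not maximal. We require that each rational prime which ramifies in $F$ or lies below $S$ either splits in $F_0$ or has all its places in $S$.

Let $V=\bigotimes_{\tau:F\to E}V_\tau$, where $V_\tau$ is a $\mathrm{GL}_{n,\mathcal O}$-stable lattice in the irreducible representation of highest weight $\lambda_\tau$. Let $\mathbb T^S$ be the spherical Hecke algebra over $\mathcal O$, with Hecke polynomials $P_w(X)$.

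Fix a maximal ideal $\mathfrak m$ in the support of $H^*(X_K,V)$. We always assume that its Galois representation $\bar\rho$ is **absolutely irreducible and decomposed generic**. The latter means that there is a prime $\ell_1\neq p$, totally split in $F$, such that at each $w\mid \ell_1$ the representation $\bar\rho$ is unramified and no two Frobenius eigenvalues have ratio $\ell_1$. By Chebotarev, $\ell_1$ can be chosen outside any finite set.

For $v\nmid p$, let $K_0(v)\supset K_1(v)$ be the subgroups of $\mathrm{GL}_n(\mathcal O_{F_v})$ with last row congruent to $(0,\dots,0,*)$ and $(0,\dots,0,1)$ respectively. For a uniformizer $a$, let $U_a$ be the Hecke operator of $\mathrm{diag}(1,\dots,1,a)$.

### The derived Hecke action

Let $\pi$ be a regular algebraic cuspidal representation contributing to $H^*(X_K,V)_{\mathfrak m}[1/p]$. Let $H_\pi$ be its generalized eigenspace, and $\rho:G_{F,S}\to\mathrm{GL}_n(\mathcal O)$ its Galois representation [HLTT, Sch]. Then $\mathbb T^S$ acts on $H_\pi$ by scalars, $H_\pi$ lies in degrees $[q_0,q_0+\ell_0]$, and $H^{q_0}_\pi\otimes\mathbb C\cong(\pi^\infty)^K$ (see [ACC, Theorem 2.4.10] and its proof). Put
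$$Z=H^1_f(F,\operatorname{ad}\rho(1)\otimes E),$$
and let $Z_{\mathcal O}$ be its preimage in $H^1(G_{F,S},\operatorname{ad}\rho(1))$.

The local derived Hecke algebra at $v\notin S$ is the Ext-algebra of the smooth representation $(\mathcal O/p^m)[\mathrm{GL}_n(F_v)/K_v]$. It acts on $H^*(X_K,V/p^m)$. Venkatesh's *global derived Hecke algebra* $\mathbb T^{\rm der}$ consists of the endomorphisms $\varprojlim t_m$ of $H^*(X_K,V)$, with $t_m$ in the algebra generated by these local actions [V, §2.13].

A *datum of level $N$* is a triple $x=(v,\gamma,\alpha)$ in which:

- $v\notin S$ has residue characteristic split in $F_0$, and $q_v\equiv1\pmod{p^N}$;
- $\gamma$ is an eigenvalue of $\rho(\mathrm{Frob}_v)$ whose reduction is a simple eigenvalue, with projector $e_\gamma\in M_n(\mathcal O)$;
- $\alpha:k_v^\times\to\mathcal O/p^N$ is a homomorphism.

The covering $X_{K_1(v)}\to X_{K_0(v)}$ turns $\alpha$ into a class $\langle\alpha\rangle\in H^1(X_{K_0(v)},\mathcal O/p^N)$. Let $\mathrm{pr}:X_{K_0(v)}\to X_K$ be the projection. Let $\mathbf 1_\gamma$ be the idempotent, polynomial in $U_a$, for the residual eigenvalue $\bar\gamma$. For $m\le N$,
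$$\partial_x(h)=\mathrm{pr}_*\bigl(\langle\alpha\rangle\cup\mathbf 1_\gamma\,\mathrm{pr}^*h\bigr)$$
is a derived Hecke operator of degree one on $H^*(X_K,V/p^m)_{\mathfrak m}$.

On the Galois side, choose $\tilde\alpha\in H^1(F_v,\mathcal O/p^N)$ inducing $\alpha$ on units, and define
$$[x]:Z_{\mathcal O}\to\mathcal O/p^N,\qquad z\mapsto \mathrm{inv}_v\bigl(\tilde\alpha\cup\operatorname{tr}(e_\gamma z)\bigr).$$

A sequence $(x_N)$, with $x_N$ of level $N$, *converges* if $\partial_{x_N}$ and $[x_N]$ are eventually constant modulo each $p^m$. Its limits are an operator on $H_\pi$ and an element of $Z^\vee$. Every sequence has a convergent subsequence.

**Theorem 1.** *Assume $p>n$ and the following.*

**(G)** *For each $w\in S$, the Weil–Deligne representation $\mathrm{WD}(\rho|_{G_{F_w}})$ has no nonzero map to its Tate twist.*

**(I)** *The projectors for the residually simple eigenvalues of the elements of $\rho(G_{F(\zeta_{p^\infty})})$ span $M_n(E)$.*

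*Then $\dim Z=\ell_0$, and:*

1. *(Reciprocity.) There is a unique action of $\bigwedge^*Z^\vee$ on $H_\pi$ in which $\lim[x_N]$ acts as $\lim\partial_{x_N}$ for every convergent sequence.*
2. *(Freeness.) The maps $\bigwedge^iZ^\vee\otimes H_\pi^{q_0}\to H_\pi^{q_0+i}$ are isomorphisms.*
3. *The algebra $\mathbb T^{\rm der}\otimes E$ preserves $H_\pi$, and its image in $\operatorname{End}(H_\pi)$ is exactly $\bigwedge^*Z^\vee$.*

Condition (G) is expected always to hold. It is automatic when $w\nmid p$ and $\pi_w$ is unramified [AHTW2].

Condition (I) holds if $\bar\rho(G_{F(\zeta_p)})$ is enormous. Indeed, that group then equals $\bar\rho(G_{F(\zeta_{p^\infty})})$, and the definition of enormous excludes any simple submodule orthogonal to all the residual projectors.

For example, let $F$ be Galois over $\mathbb Q$ and strictly contain $F_0$. By Serre's open image theorem and the verifications at the end of [AC], Theorem 1 applies to every modular elliptic curve over $F$ without complex multiplication, at all large totally split $p$.

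### Compatibility without a nilpotent ideal

**Theorem 2.** *Let $T$ be the image of $\mathbb T^S$ in $\operatorname{End}(H^*(X_K,V/p^N)_{\mathfrak m})$. There is a continuous $\rho_T:G_{F,S}\to\mathrm{GL}_n(T)$ with $\det(X-\rho_T(\mathrm{Frob}_w))=P_w(X)$ for $w\notin S$. It has the following properties.*

1. *Let $v\mid p$. There are an integer $h_v$ and a finite extension $F'_v/F_v$, depending only on $\lambda,K_v,K_{v^c}$, such that $\rho_T|_{G_{F'_v}}$ is a subquotient of a lattice in a semistable representation with Hodge–Tate weights in $[-h_v,h_v]$.*
2. *If $v\mid p$ and $K_v,K_{v^c}$ are maximal, then $\rho_T|_{G_{F_v}}$ comes from Kisin's crystalline lifting ring with $\tau$-Hodge–Tate weights $\{\lambda_{\tau,j}+n-j\}_j$.*
3. *Let $v\in S$ have residue characteristic split in $F_0$, with $q_v\equiv1\pmod p$. Suppose that $K_1(v)\subset K_v\subset K_0(v)$, that $K_{v^c}$ is maximal, and that $\bar\rho$ is unramified at $v$ and $v^c$. Let $\bar\gamma$ be a simple eigenvalue of $\bar\rho(\mathrm{Frob}_v)$. Adjoin all $U_a$ to $T$ and localize at $U_a\equiv\bar\gamma$. Over this ring, $\rho_T$ is unramified at $v^c$. At $v$ it is the sum of an unramified representation and a character $\chi$ with $\chi(\mathrm{Art}\,a)=U_a$.*

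### Previous work

Venkatesh [V, Theorems 7.6 and 8.5] proved freeness and reciprocity conditionally. He assumed that torsion classes have Galois representations with the expected local properties. He also required large $p$, minimal level and no congruences. He predicted the general rational statement in his introduction, and raised the prospect of an unconditional proof.

The dual action of the derived deformation ring was constructed conditionally in [GV]. Molin [Mo] recently constructed it in characteristic zero over CM fields. That is a different action, and a priori it depends on patching choices. Theorem 1 concerns the derived Hecke operators themselves and gives a canonical action. It allows congruences, torsion, and arbitrary weight and level at $p$.

The representation $\rho_T$ was constructed modulo a nilpotent ideal in [Sch, NT]. For totally split $p$, [CGH] removed this ideal from the existence statement. The compatibility theorems at $p$ and at Taylor–Wiles places [ACC, AC, CN, He, AHTW1] hold modulo a nilpotent ideal; see also the introduction of [AHTW2]. Theorem 2(2) removes the ideal from [CN, Theorem 1.3] and weakens its condition on $p$-adic places.

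This removal is needed for Theorem 1. The Koszul complex on $y_1^2,\dots,y_{\ell_0}^2$ over $E[[y_1,\dots,y_s]]$ satisfies everything that patching modulo nilpotents yields, but its degree-one operators all vanish.

We do not treat imaginary quadratic or totally real fields, nor Venkatesh's further conjecture on rational structures.

### Method

We start from the two ideas in A'Campo's paper [AC]. One is to shift cohomological degrees by deepening the level at auxiliary $p$-adic places, an idea he credits to Caraiani, Newton and Scholze. The other is to patch and then localize at a characteristic zero point.

His degree shifting is an induction through spectral sequences, which produces nilpotent ideals. We pass to infinite auxiliary level and replace the induction by a single truncation. The use of vanishing at infinite level to avoid nilpotents is inspired by [CGH].

## 2. Exact degree shifting

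Let $\tilde G=U(n,n)$ be the quasi-split unitary group over $F^+$. Let $P=G\ltimes U$ be its Siegel parabolic, with $G=\operatorname{Res}_{F/F^+}\mathrm{GL}_n$ identified with the lower right block. Its locally symmetric spaces $\tilde X$ have dimension $2d$.

The unnormalized Satake map $\mathcal S:\tilde{\mathbb T}^S\to\mathbb T^S$ sends the Hecke polynomial $\tilde P_w$ to $P_wP'_w$. Here $P'_w$ is obtained from $P_{w^c}$ by the rule corresponding to $\rho\mapsto\rho'=\rho^{c,\vee}\omega^{1-2n}$. Put $\tilde{\mathfrak m}=\mathcal S^{-1}(\mathfrak m)$.

In this section assume that $\bar\rho\oplus\bar\rho'$ is decomposed generic, and that $\lambda_{\tau,1}+\lambda_{\tau c,1}\le0$ for all $\tau$. Note that (F) forces $f>1$. We use four known results.

**(U1)** [CS, Theorem 1.1] We have $H^i(\tilde X,\mathbb F_p)_{\tilde{\mathfrak m}}=0$ for $i<d$, and $H^i_c(\tilde X,\mathbb F_p)_{\tilde{\mathfrak m}}=0$ for $i>d$. By Hochschild–Serre and dévissage, the same holds for coefficients in any finitely generated $\mathcal O$-module with a continuous action of the level at $S$. In particular, the localized $H^d$ of a lattice is torsion-free.

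**(U2)** [ACC, Lemma 4.3.6, Theorem 2.4.11 and its proof] Any dominant weight can be modified at one prescribed embedding of $F^+$ so that, at every level $\tilde K$, the space $H^d(\tilde X_{\tilde K},\tilde V)_{\tilde{\mathfrak m}}\otimes\overline{\mathbb Q}_p$ is a direct sum of spaces $(\tilde\pi^\infty)^{\tilde K}$ with $\tilde\pi$ cuspidal.

**(U3)** [ACC, Theorem 2.3.3] Such a $\tilde\pi$, of weight $\tilde\lambda$, has a $2n$-dimensional representation $r(\tilde\pi)$ of $G_{F,S}$ with Frobenius polynomials $\tilde P_w$. It is de Rham with weights $\tilde\lambda_{\tau,j}+2n-j$. At each place whose residue characteristic splits in $F_0$, its Frobenius-semisimple Weil–Deligne representation corresponds to the local component of $\tilde\pi$.

**(U4)** [NT, Theorem 4.2] We have $H^*_c(X_K,W)_{\mathfrak m}=H^*(X_K,W)_{\mathfrak m}$ for every finite smooth $\mathcal O[K_S]$-module $W$.

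### Weights and levels

Let $\Sigma$ be a nonempty set of $p$-adic places of $F^+$. Put
$$r=n^2\sum_{\bar w\in\Sigma}[F^+_{\bar w}:\mathbb Q_p],$$
and write $V=V^\Sigma\otimes V_\Sigma$.

At embeddings outside $\Sigma$, take the irreducible representation of $\tilde G$ of highest weight
$$(-\lambda_{\tau c,n},\dots,-\lambda_{\tau c,1},\lambda_{\tau,1},\dots,\lambda_{\tau,n}).$$
The $U$-invariants of the tensor product of these representations are $V^\Sigma[1/p]$. Let $\tilde V^\Sigma$ be generated from $V^\Sigma$ by the distribution algebra of the opposite unipotent radical. By the Poincaré–Birkhoff–Witt decomposition it is a $\tilde G$-stable lattice. The submodule $V^\Sigma$ is a weight space for the centre of $G$, so it is a $G$-equivariant direct summand.

Define $\tilde K^\Sigma$ to be hyperspecial outside $S$. At the remaining places outside $\Sigma$, take the product of $K_{\bar w}$ with a deep principal congruence subgroup. We allow one exceptional *marked* place $v$, with $\bar v\notin\Sigma$, of one of two kinds:

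- **(a)** $v$ is as in Theorem 2(3), and $\tilde K_{\bar v}\subset\mathrm{GL}_{2n}(\mathcal O_{F_v})$ is defined by the same condition on the last row as $K_v$. Put $\nu=1$.
- **(b)** $v$ is as in Theorem 2(2), and $\tilde K_{\bar v}$ is the Siegel parahoric. Put $\nu=n$.

In all cases $\tilde K^\Sigma\cap P=K^\Sigma\ltimes(\tilde K^\Sigma\cap U)$.

At a marked place put $u=\mathrm{diag}(1_{2n-\nu},a1_\nu)$ and $\tilde U_a=[\tilde K_{\bar v}u\tilde K_{\bar v}]$. In case (b), fix one uniformizer $a$ and rescale the action of $u$ on coefficients so that it is the identity on $V^\Sigma$. It then preserves $\tilde V^\Sigma$.

Let $\tilde{\mathbb T}$ be generated by $\tilde{\mathbb T}^S$ and these operators, and set $\mathcal S(\tilde U_a)=[KuK]$. This is $U_a$ in case (a), and translation by a central element in case (b).

Finally choose a lattice $\tilde V_\Sigma$ such that $\tilde V=\tilde V^\Sigma\otimes\tilde V_\Sigma$ satisfies (U2). Let $L_b\subset\tilde G(F^+_\Sigma)$ be the principal congruence subgroup of level $p^b$.

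**Proposition 3.** *Suppose $q+r\ge d$. For all large $b$, the $\tilde{\mathbb T}$-module $H^q(X_K,V/p^N)_{\mathfrak m}$ is a subquotient of a finite direct sum of copies of $H^d(\tilde X_{\tilde K^\Sigma L_b},\tilde V)_{\tilde{\mathfrak m}}$.*

**Proof.** *Step 1: the complexes.* Put $A=\mathcal O/p^N$. The group $U\cap L_b$ is isomorphic to $\mathbb Z_p^r$, and $K_\Sigma$ acts on its top cohomology through a character $\delta$ independent of $b$. Put $W=V_\Sigma\otimes\delta^{-1}\otimes A$.

Choose $b_0$ so that $G\cap L_{b_0}$ lies in $K_\Sigma$ and acts trivially on $W$. Set
$$L=K_\Sigma L_{b_0},\qquad U_0=U\cap L_{b_0},\qquad J=L\cap P=K_\Sigma\ltimes U_0.$$
Then $W$ is a representation of $L/L_{b_0}$.

Consider the compactly supported, ordinary and Borel–Serre boundary cochains of $\tilde X_{\tilde K^\Sigma L_b}$, with coefficients $\tilde V^\Sigma\otimes A$. We use Godement resolutions, so that Hecke operators act on the complexes themselves. Their direct limits over $b$ form an exact triangle
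$$\mathcal C_c\to\mathcal C\to\mathcal B$$
of complexes of smooth $\tilde{\mathbb T}[L]$-modules.

Write $\Phi^i(\mathcal Z)=H^i(L,\mathcal Z\otimes_AW)$. By Hochschild–Serre, applying $\Phi^i$ to these complexes gives the corresponding cohomology at level $\tilde K^\Sigma L$, with coefficients $\tilde V^\Sigma\otimes W$.

Likewise let $\mathcal D$ be the direct limit of the compactly supported cochains of $X_{K^\Sigma(G\cap L_b)}$, with coefficients $V^\Sigma\otimes A$. The group $J$ acts on it through $K_\Sigma$. Its cohomology lies in degrees at most $d-1$.

*Step 2: a map to the boundary.* The locally symmetric space of $P$ at level $P\cap\tilde K^\Sigma L_b$ is open in the boundary. It is a bundle of compact tori over $X_{K^\Sigma(G\cap L_b)}$. Its $L$-translates are disjoint and indexed by $J\backslash L/L_b$. Pullback, the inclusion $V^\Sigma\subset\tilde V^\Sigma$, and extension by zero therefore give
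$$\iota:\operatorname{Ind}_J^L\mathcal D\to\mathcal B.$$
This map is equivariant for spherical operators, by the Iwasawa decomposition and the definition of $\mathcal S$.

At a marked place,
$$\tilde K_{\bar v}u\tilde K_{\bar v}=\coprod_y n_yu\tilde K_{\bar v},\qquad n_y=\begin{pmatrix}1&0\\ay&1_\nu\end{pmatrix},\quad y\bmod a.$$
An element $g$ lies in $P\tilde K_{\bar v}$ exactly when the span of its last $n$ rows contains the rows of a matrix $(ax,1_\nu)$ with $x$ integral. If $gn_yu$ has this property, the corresponding span for $g$ contains the rows of $(a^2x-ay,1_\nu)$. Hence $g\in P\tilde K_{\bar v}$, so $\tilde U_a$ preserves the support condition. If $g\in P$, the first $n$ columns of $y$ must moreover vanish modulo $a$. The surviving $n_yu$ are exactly the coset representatives of $[KuK]$. Thus $\iota$ is $\tilde{\mathbb T}$-equivariant.

*Step 3: injectivity.* Put
$$M^i=\Phi^i(\operatorname{Ind}_J^L\mathcal D)_{\mathfrak m}=H^i(J,\mathcal D\otimes W)_{\mathfrak m}.$$
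The Hochschild–Serre sequence for $U_0\subset J$ shows that the unlocalized group is finite, so $M^i$ is a direct summand of it. Together with (U4), it also shows that $M^i$ is unchanged if we forget supports. We claim that $\iota$ is injective on $M^i$.

Let $\mathcal D^\infty$ be the limit, over all levels at $p$, of the ordinary $A$-valued cochains for $G$. Shrinking the unipotent level by $p^N$ kills the positive-degree $A$-cohomology of the torus fibres. So $\mathcal D^\infty$ also computes the analogous limit for $P$.

Let $U_1$ be the unipotent level at the $p$-adic places outside $\Sigma$. After forgetting supports, $\iota$ followed by restriction to the space of $P$ becomes
$$H^i(K_p\ltimes U_0,\mathcal D^\infty\otimes V^\Sigma\otimes W)\to H^i(K_p\ltimes(U_0\times U_1),\mathcal D^\infty\otimes\tilde V^\Sigma\otimes W).$$
This is inflation followed by inclusion of coefficients. Restriction and the projection $\tilde V^\Sigma\to V^\Sigma$ give a left inverse, proving the claim.

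*Step 4: the shift.* Let $\mathcal R_j=R\Gamma(p^jU_0,A)$, in the derived category of smooth $K_\Sigma$-modules. By the Künneth formula, corestriction $\mathcal R_{j+N}\to\mathcal R_j$ is bijective on $H^r$ and zero in lower degrees.

A composite of $r$ maps that vanish on cohomology, between complexes in degrees $[0,r-1]$, is zero. Hence $\mathcal R_{rN}\to\mathcal R_0$ factors through the top cohomology of $\mathcal R_{rN}$. This makes $A(\delta)[-r]$ a direct summand of $\mathcal R_0$. Since
$$R\Gamma(J,\mathcal D\otimes W)=R\Gamma(K_\Sigma,\mathcal D\otimes W\otimes^{\mathbf L}\mathcal R_0),$$
the module $H^q(X_K,V/p^N)_{\mathfrak m}$ is a Hecke-equivariant direct summand of $M^{q+r}$.

*Step 5: truncation.* Localize at $\tilde{\mathfrak m}$. By (U1), $\mathcal C$ has cohomology in degrees $\ge d$, and $\mathcal C_c$ in degrees $\le d$. So there is an exact triangle
$$\mathcal H[-d]\to\mathcal C\to\tau_{\ge d}\mathcal B,\qquad \mathcal H=\operatorname{im}(H^d\mathcal C_c\to H^d\mathcal C).$$

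Put $i=q+r\ge d$, and let $z\in M^i$. By (U1), $\Phi^{i+1}(\mathcal C_c)=0$. Therefore $\iota(z)$ lifts to some $\tilde z\in\Phi^i(\mathcal C)$.

The composite $\operatorname{Ind}_J^L\mathcal D\to\tau_{\ge d}\mathcal B$ is zero in the derived category, because its source lies in degrees $\le d-1$. Thus $\tilde z$ dies in $\Phi^i(\tau_{\ge d}\mathcal B)$, and so comes from $H^{i-d}(L,\mathcal H\otimes W)$. By Step 3, $M^i$ is a $\tilde{\mathbb T}$-subquotient of this last group.

*Step 6: return to finite level.* Let $\mathcal H_b$ be the image of $H^d_c$ in $H^d$ at level $L_b$, localized at $\tilde{\mathfrak m}$. Then
$$H^{i-d}(L,\mathcal H\otimes W)=\varinjlim_b H^{i-d}(L/L_b,\mathcal H_b\otimes W).$$
Since $M^i$ is finite, it is a subquotient of each term with $b$ large. Computing that term with group cochains shows that it is a subquotient of a finite sum of copies of $\mathcal H_b$.

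For large $b$, the group $L_b$ acts trivially on $\tilde V_\Sigma/p^N$. Then $\mathcal H_b\otimes\tilde V_\Sigma$ is the image of $H^d_c(\tilde V/p^N)$ in $H^d(\tilde V/p^N)$. By (U1), $H^d_c(\tilde V)\to H^d_c(\tilde V/p^N)$ is surjective. So this image lies in the image of $H^d(\tilde V)$. ∎

## 3. Proof of Theorem 2

We use Chenevier's determinants. A determinant of a group is determined by the characteristic polynomials of group elements, and is defined over the ring of their coefficients [Ch, Corollary 1.14]. Over a henselian local ring, a Cayley–Hamilton algebra with split, absolutely irreducible residual determinant is a matrix algebra [Ch, Theorem 2.22]. In particular, such a determinant comes from a representation, unique up to conjugacy.

### Twisting

The assertions are unaffected by enlarging $E$. Twisting $V$ by powers of the determinant twists the Hecke action by powers of $\omega$ [ACC, §2.2]. By a twist depending only on $\lambda$, we arrange that $\lambda_{\tau,1}+\lambda_{\tau c,1}\le0$. We take $k$ to contain all eigenvalues of $\bar\rho$, and the residual eigenvalues of the central translations in case (b).

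Fix a prime $l>\max(2n+1,2f)$ not dividing $p|k^\times|$. Put $\mathcal O'=\mathcal O[\mu_l]$ and $T'=T\otimes_{\mathcal O}\mathcal O'$. Call a Dirichlet character $\psi$ of order $l$ and prime conductor *admissible* if it is unramified and nontrivial at $\ell_1$ and at each prime below $S$. By Kummer theory and Chebotarev there are infinitely many, even if we impose the same condition at one more prime. Nontrivial powers of admissible characters are admissible.

Let $\phi$ be a Frobenius lift at a place in $S$ or above $\ell_1$. The eigenvalues of $\phi$ on $\bar\rho\psi$ and on $\bar\rho'\psi^{-1}$ lie in the distinct cosets
$$k^\times\psi(\phi)\quad\text{and}\quad k^\times\psi(\phi)^{-1}.\tag{3.1}$$
So these two representations are not isomorphic, and their sum is decomposed generic.

Pull back to a level of $l$-power index at the conductor of $\psi$, and multiply by $\psi\circ\mathrm{Art}\circ\det$. This embeds our cohomology, with its Hecke action twisted by $\psi$, in a module to which §2 applies.

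Proposition 3 then gives a homomorphism from a Hecke algebra $\tilde T$ for $\tilde G$ to the Hecke algebra of our module. By (U1) and (U2), the spherical algebra $\tilde T$ is finite, flat and reduced over $\mathcal O'$. By (U3) there is a representation
$$\tilde\rho:G_F\to\mathrm{GL}_{2n}(\tilde T\otimes\overline{\mathbb Q}_p)$$
whose determinant is defined over $\tilde T$.

### Existence

Take $\Sigma$ to consist of all $p$-adic places. Then $r=d$, so every degree $q$ is allowed. Let $R_w,R'_w$ be the reciprocal polynomials of $P_w,P'_w$. For each admissible $\psi$ we get a continuous $T'$-valued determinant $D_\psi$, unramified outside $S$ and the conductor, with
$$D_\psi(1-X\mathrm{Frob}_w)=R_w(\psi(w)X)\,R'_w(\psi(w)^{-1}X).$$
We separate the two factors as in [Sch, §V.3], giving the details to show that no nilpotent ideal is needed.

Let $\Omega_\psi=\{g:\psi(g)\ne1\}$. If $\mathrm{Frob}_w\in\Omega_\psi$, the values of the $D_{\psi^j}$ determine $R_w(YX)R'_w(Y^{-1}X)$ by interpolation in $Y$, because $l-1\ge2n+1$. Hence they determine the pair $(R_w,R'_w)$. So this pair extends to a locally constant function $\mathbf R_\psi$ on $\Omega_\psi$.

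If $\psi,\psi'$ have different conductors, their functions agree on $\Omega_\psi\cap\Omega_{\psi'}$ by Chebotarev. Let $I_\psi$ be the closed normal subgroup generated by inertia at the conductor of $\psi$. Given $h\in I_\psi$ and $g,gh\in\Omega_\psi$, choose $h'\in I_{\psi'}$ with $h'g\in\Omega_{\psi'}$. Then
$$\mathbf R_\psi(g)=\mathbf R_{\psi'}(h'g)=\mathbf R_{\psi'}(h'gh)=\mathbf R_\psi(gh).$$
Thus $\mathbf R_\psi$ descends to a function $g\mapsto(R_g,R'_g)$ on a finite quotient $\Gamma$ of $G_{F,S}$, independent of $\psi$. It has the right value at every $w\notin S$, since $\mathrm{Frob}_w\in\Omega_\psi$ for some $\psi$.

Now $D_\psi$ is a determinant of $\Gamma\times\mu_l$. The central idempotents of $T'[\mu_l]$ factor it into determinants $D_j$ of $\Gamma$ [Ch, Lemma 2.2]:
$$\prod_{j\bmod l}D_j(1-\zeta^jXg)=R_g(\zeta X)R'_g(\zeta^{-1}X)\qquad(\zeta\in\mu_l).$$
Taking $g=1$ and reducing to the residue field shows that $D_{\pm1}$ have dimension $n$ and the others have dimension zero. Interpolation gives $D_1(1-Xg)=R_g(X)$. So $D_1$ is defined over $T$, and it comes from the required representation $\rho_T$.

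### Passing from $\tilde\rho$ to $\rho_T$

Suppose Proposition 3 gives a map $\tilde T\to B$, where $B$ is a finite local $T'$-algebra. Let $\mathcal E$ be the $\tilde T$-span of $\tilde\rho(G_F)$. Then $\rho_T\psi\oplus\rho_T'\psi^{-1}$ induces a surjection
$$\mathcal E\otimes_{\tilde T}B\twoheadrightarrow M_n(B)\times M_n(B).\tag{3.2}$$
Indeed, $B[G_F]$ surjects onto the right side by Nakayama's lemma. If $x\in\tilde T[G_F]$ vanishes in $\mathcal E$, then $\operatorname{tr}\tilde\rho(xg)=0$ for all $g$. Its image on the right is therefore zero, since the trace pairing there is perfect.

### Property (3)

Keep $\Sigma$ as above and mark $v$ as in (a). Localize further at $\tilde U_a\equiv\bar\gamma\psi(v)$. By (3.1), this is a simple residual eigenvalue of Frobenius in dimension $2n$.

Let $\Pi$ be the component at $v$ of a contributing $\tilde\pi$. By Casselman's canonical lifting theorem, the part of $\Pi^{\tilde K_{\bar v}}$ where $\tilde U_a$ is invertible is computed by the Jacquet module of type $(2n-1,1)$. So the normalized Jacquet module has a constituent $\Pi_0\otimes\eta$, where $\Pi_0$ is spherical and $q_v^{(2n-1)/2}\eta(a)$ is the eigenvalue of $\tilde U_a$.

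Since the residual eigenvalue is simple and $q_v\equiv1\pmod p$, no twist of $\eta$ by an integral power of $|\cdot|$ occurs in the cuspidal support of $\Pi_0$. Hence $\Pi_0\times\eta$ is irreducible and equals $\Pi$, and the localized space of invariants is a line. Thus $\tilde T$ remains reduced with the $\tilde U_a$ adjoined. By (U3), $r(\tilde\pi)|_{G_{F_v}}$ is the sum of an unramified representation and the character $\mathrm{Art}\,a\mapsto\tilde U_a$.

Let $e\in\mathcal E$ be the Hensel idempotent of a Frobenius lift for the simple eigenvalue. We have shown that $e$ commutes with $G_{F_v}$, that inertia fixes $1-e$, and that $\phi e=\tilde U_ae$ for each lift $\phi$ of $\mathrm{Art}\,a$. Under (3.2), $e$ maps to a rank one idempotent in the first factor and to zero in the second. These identities give (3), after untwisting by $\psi$.

### Properties (1) and (2)

The ring $T$ embeds in the product of the Hecke algebras of the individual degrees. So it suffices to treat one degree $q$.

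Take $\Sigma$ to be all $p$-adic places other than $\bar v$. By (F), $r\ge d/2$, so one of $q$ and $d-1-q$ is at least $d-r$. Poincaré duality and (U4) exchange these degrees, replacing $(V,\rho_T)$ by $(V^\vee,\rho_T^\vee\omega^{1-n})$. This preserves our hypotheses and both assertions. We may therefore assume $q+r\ge d$, and make the twists above after this reduction.

For (1), the representations with a $\tilde K_{\bar v}$-fixed vector lie in finitely many Bernstein components. By (U3), all the $r(\tilde\pi)$ become semistable over one extension $F'_v$, and their weights depend only on $\lambda$. Now $\mathcal E$ is a lattice in a subrepresentation of a sum of these representations. By (3.2), $\rho_T\psi$ is a quotient of a finite sum of copies of $\mathcal E$. Since $\psi$ is unramified at $v$, this proves (1).

For (2) we adapt the local lifting argument of [CN, §3]. Mark $v$ as in (b). The residual eigenvalues of $\mathcal S(\tilde U_a)$ on our twisted module lie in $k^\times\psi(v)^n$. Let $\tilde T$ be the spherical algebra acting on the corresponding summand of $H^d$.

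We use [CN, Theorem 3.1.2]: if $\tilde U_a$ has a unit eigenvalue $\mu$ on $\tilde\pi$, then $r(\tilde\pi)|_{G_{F_v}}$ has an $n$-dimensional crystalline subrepresentation $r_1$. It has the $n$ smallest Hodge–Tate weights at each embedding, and $\det r_1(\mathrm{Art}\,a)\in\mathbb Z_p^\times\mu$. (Our operator is conjugate to the one used there by $\left(\begin{smallmatrix}0&1\\a&0\end{smallmatrix}\right)$, which normalizes the parahoric.) Here those weights are $\lambda_{\tau,j}+n-j$.

Let $\phi$ lift $\mathrm{Art}\,a$. If $j$ residual eigenvalues of $r_1(\phi)$ lie in the first coset of (3.1), then their total product lies in $k^\times\psi(v)^{2j-n}$. It also lies in $k^\times\psi(v)^n$, so $j=n$.

Let $e\in\mathcal E$ be the Hensel idempotent of $\phi$ for the first coset. At every point of $\tilde T[1/p]$, its image is $r_1$. Hence $g\mapsto ege$ is a representation of $G_{F_v}$ in $e\mathcal Ee$. This is a Cayley–Hamilton algebra of degree $n$ that surjects onto a residual $n\times n$ matrix algebra, so it is $M_n(\tilde T)$.

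By (3.2), this representation specializes to $\rho_T\psi|_{G_{F_v}}$. All its characteristic zero points are crystalline of the required weights. As $\tilde T$ is flat and reduced, it comes from Kisin's ring. Untwisting by $\psi$ proves (2). ∎

## 4. Proof of Theorem 1

By the de Rham theorem of [AC], $\rho$ is de Rham with distinct Hodge–Tate weights. Put $h=\dim H^1_f(F,\operatorname{ad}\rho\otimes E)$. The Euler characteristic formula for Selmer groups [FPR, II.2.2] gives $h-\dim Z=1+fn(n-1)-fn^2$, that is,
$$\dim Z=h+\ell_0.\tag{4.1}$$
For $\operatorname{ad}\rho\otimes E$, condition (G) gives $H^1_f=H^1$ at $w\in S$ prime to $p$, and $H^1_f=H^1_g$ at $w\mid p$ [BK, §3].

Fix a nonprincipal ultrafilter on the positive integers. Limits and the phrase "almost all $N$" will refer to it. For any sequence of data, the resulting limits are also those of a convergent subsequence.

A *system* consists of $s$ sequences of data $x_{i,N}=(v_{i,N},\gamma_{i,N},\alpha_{i,N})$ of level $N$. We require that each $\alpha_{i,N}$ has image $\mathbb Z/p^N$, and that for each $N$ the places in $Q_N=\{v_{i,N}\}_i$ have distinct residue characteristics. Define
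$$\beta:E^s\to Z^\vee,\qquad \xi\mapsto\sum_i\xi_i\lim_N[x_{i,N}].$$
Call the system *complete* if $\beta$ is surjective.

**Lemma 4.** *Given finite sets $B_N$ of rational primes, there is a complete system in which $Q_N$ avoids $B_N$.*

**Proof.** This is the usual argument, in the characteristic zero form used in [AHTW2]. Let $F_\infty$ be the field cut out by $\rho\oplus\omega$. The Lie algebra $\mathfrak g$ of its Galois group is reductive and acts semisimply on $\operatorname{ad}\rho(1)\otimes E$.

There are no $\mathfrak g$-invariants. Otherwise Clifford theory would make $\rho$ and $\rho(1)$ isomorphic on an open subgroup, which their determinants forbid. So the Lie algebra cohomology vanishes. By Lazard's comparison theorem, $H^1(F_\infty/F,\operatorname{ad}\rho(1)\otimes E)=0$.

Thus each nonzero $z\in Z$ has $z(\tau)\ne0$ for some $\tau\in G_{F_\infty}$. By (I), there are $\sigma\in G_{F(\zeta_{p^\infty})}$ and a residually simple projector $e$ of $\rho(\sigma)$ with $\operatorname{tr}(ez(\tau))\ne0$. Since $z(\tau\sigma)=z(\tau)+z(\sigma)$, we may replace $\sigma$ by $\tau\sigma$ if necessary and assume $\operatorname{tr}(ez(\sigma))\ne0$.

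The functionals $z\mapsto\operatorname{tr}(ez(\sigma))$ vanish on coboundaries, and we have shown that finitely many of them span $Z^\vee$. For each of these, Chebotarev supplies infinitely many places of degree one whose Frobenius agrees with $\sigma$ modulo $p^N$ under $\rho$, $\omega$ and cocycles generating $Z_{\mathcal O}$. By local duality, a suitable surjection $\alpha$ makes $[x]$ equal to that functional modulo $p^N$. ∎

**Lemma 5.** *For $m\le N$, the map $\prod_i\mathbf 1_{\gamma_{i,N}}\circ\mathrm{pr}^*$ identifies $H^*(X_K,V/p^m)_{\mathfrak m}$ with the localization of $H^*(X_{K_0(Q_N)},V/p^m)$ at $\mathfrak m$ and the $\bar\gamma_{i,N}$. Its inverse is $\mathrm{pr}_*$.*

**Proof.** Omitting finitely many spherical operators does not change the localization at $\mathfrak m$, by Chebotarev and the existence of residual Galois representations [Sch]. We describe one place $v$; the operators at different places commute.

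Since $q_v=1$ in $\mathcal O/p^m$, the Iwahori–Hecke algebra is the group algebra of $\mathbb Z^n\rtimes S_n$. Let $X_1,\dots,X_n$ be the standard translations. As $p>n$, the cohomology groups at levels $K$ and $K_0(v)$ are the invariants of $S_n$ and $S_{n-1}$ in the Iwahori-level cohomology. The operator $U_a$ is $X_n$.

At every maximal ideal above $\mathfrak m$, the polynomial $\prod(X-X_j)$ reduces to the characteristic polynomial of $\bar\rho(\mathrm{Frob}_v)$ [ACC, Theorem 3.1.1]. So the $n$ idempotents for $X_j\equiv\bar\gamma$ are orthogonal, sum to one, and are permuted by $S_n$. The module is therefore induced from $S_{n-1}$, and the claim follows. ∎

**Proposition 6.** *We have $\dim Z=\ell_0$. For a complete system, the map $E^s\to\operatorname{End}(H_\pi)$ given by $\xi\mapsto\sum_i\xi_i\lim\partial_{x_{i,N}}$ factors through $\beta$. It defines an action of $\bigwedge^*Z^\vee$ satisfying Theorem 1(2).*

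**Proof.** *Step 1: patching.* Put
$$\Lambda=\mathcal O[[\mathbb Z_p^s]]=\mathcal O[[y_1,\dots,y_s]],\qquad\Lambda_N=(\mathcal O/p^N)[(\mathbb Z/p^N)^s].$$
The $\alpha_{i,N}$ define a $(\mathbb Z/p^N)^s$-covering of $X_{K_0(Q_N)}$. Localize its cohomology complex, with coefficients $V/p^N$, as in Lemma 5. Represent the result by a minimal finite free $\Lambda_N$-complex $C_N$. We normalize so that the diamond operator of a unit $t$ at $v_{i,N}$ is $(1+y_i)^{\alpha_{i,N}(t)}$.

By Lemma 5, the ranks of $C_N$ do not depend on $N$. After choosing bases, there are for each $m$ only finitely many possibilities for:

- the complex $C_N\otimes\Lambda_m$;
- the $\Lambda$-algebra of spherical operators in its homotopy endomorphism ring;
- the identification of Lemma 5 modulo $p^m$.

These data are therefore constant for almost all $N$. Taking the inverse limit over $m$ gives a finite free $\Lambda$-complex $C$ and a finite commutative $\Lambda$-algebra $T^\sharp\subset\operatorname{End}_{D(\Lambda)}(C)$, with
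$$H^*(C\otimes_\Lambda\mathcal O)=H^*(X_K,V)_{\mathfrak m}.$$
By Theorem 2 and Chebotarev, $T^\sharp$ and $\mathbb T^S$ have the same image on this module.

Let $T_\infty$ be the image of $T^\sharp$ acting on $H^*(C)\oplus H^*(C\otimes\mathcal O)$. The kernel of $T^\sharp\to T_\infty$ is nilpotent. Let $T_m$ be the image of $T^\sharp$ acting on
$$\bigoplus_{j\le m}\bigl(H^*(C\otimes\Lambda_j)\oplus H^*(C\otimes\mathcal O/p^j)\bigr).$$
Cohomology commutes with these inverse limits. So, by compactness, every finite quotient of $T_\infty$ is a quotient of some $T_m$.

For almost all $N$, the ring $T_m$ lies in a product of Hecke algebras to which Theorem 2 applies. It therefore carries a representation of $G_F$, unramified outside $S\cup Q_N$. This representation satisfies Theorem 2(1) with fixed $h_v,F'_v$, and has the inertial action at $Q_N$ given by Theorem 2(3). Its characteristic polynomials generate $T_m$ over $\Lambda$.

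Let $\hat\Lambda=E[[y_1,\dots,y_s]]$, and let $\hat T$ be the completed local ring of $T_\infty$ at the point defined by $\pi$. The corresponding idempotent of $T^\sharp\otimes\hat\Lambda$ cuts out a perfect summand $\hat C$ of $C\otimes\hat\Lambda$. Its cohomology is a $\hat T$-module, and $H^*(\hat C\otimes E)=H_\pi$.

*Step 2: the tangent space.* Let $\mathfrak t$ be the tangent space of $\hat T$, and define $\mathrm{res}:\mathfrak t\to E^s$ by $\theta\mapsto(\theta(y_i))_i$. We claim that
$$\mathrm{res}(\mathfrak t)\subset\ker\beta,\qquad\dim\ker(\mathrm{res})\le h.\tag{4.2}$$

After scaling, $\theta$ defines a homomorphism $T_\infty\to\mathcal O[\varepsilon]/(\varepsilon^2)$. Modulo $p^m$ it factors through some $T_{m'}$. For almost all $N$ we obtain a first-order deformation of $\rho\bmod p^m$, hence a class
$$c_{N,m}\in H^1(G_{F,S\cup Q_N},\operatorname{ad}\rho/p^m).$$
These classes are linear in $\theta$ and compatible in $m$. By Theorem 2(3),
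$$c_{N,m}-\theta(y_i)\,\tilde\alpha_{i,N}\,e_{\gamma_{i,N}}\quad\text{is unramified at }v_{i,N}.\tag{4.3}$$

For $w\in S$, the groups $H^1(F_w,\operatorname{ad}\rho/p^m)$ are finite. So the restrictions of the $c_{N,m}$ have a limit $c_w\in H^1(F_w,\operatorname{ad}\rho)$.

Liu's theorem [Li] says that a lattice is semistable if all its reductions are subquotients of semistable lattices with weights in a fixed interval. With Theorem 2(1), it shows that for $w\mid p$ the deformation defined by $c_w$ is potentially semistable. By (G), the image of $c_w$ after inverting $p$ lies in $H^1_f$ for every $w\in S$. Hence $c_w$ pairs to zero with every $z\in Z_{\mathcal O}$.

The local invariants of $c_{N,m}\cup z$ sum to zero. For almost all $N$, only the places of $Q_N$ contribute. By (4.3),
$$\sum_i\theta(y_i)\,[x_{i,N}](z)\equiv0\pmod{p^m}.$$
This proves the first assertion of (4.2).

If $\mathrm{res}(\theta)=0$, then (4.3) puts $c_{N,m}$ in the finite group $H^1(G_{F,S},\operatorname{ad}\rho/p^m)$. Taking limits gives a linear map $\ker(\mathrm{res})\to H^1_f(F,\operatorname{ad}\rho\otimes E)$. Suppose it kills $\theta$. After scaling again, $c_{N,m}=0$ for each $m$ and almost all $N$. Then $\theta$ kills $\Lambda$ and all characteristic polynomials modulo $p^m$, so $\theta=0$. This proves (4.2).

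*Step 3: regularity.* By (4.1), (4.2) and completeness,
$$\dim\hat T\le\dim\mathfrak t\le h+s-\dim Z=s-\ell_0.$$

We apply [CG, Lemma 6.2]. It concerns a perfect $\hat\Lambda$-complex whose reduction is nonzero and lies in degrees $[q_0,q_0+\ell_0]$. The cohomology of such a complex has dimension at least $s-\ell_0$. If equality holds, it is concentrated in the top degree and has depth $s-\ell_0$.

So equality holds throughout, and $\hat T$ is regular. The complex $\hat C$ resolves $M=H^{q_0+\ell_0}(\hat C)$, which is free over $\hat T$ by the Auslander–Buchsbaum formula.

The maximal ideal of $\hat T$ kills $M/(y_1,\dots,y_s)M=H_\pi^{q_0+\ell_0}$. Hence the $y_i$ generate that ideal, and $\hat\Lambda\to\hat T$ is surjective. In particular $\mathrm{res}$ is injective, so
$$s-\ell_0=\dim\mathfrak t\le\dim\ker\beta=s-\ell_0-h.$$
Thus $h=0$, $\dim Z=\ell_0$, and $\mathfrak t=\ker\beta$.

*Step 4: the operators.* We follow Venkatesh's Koszul computation. Write $\hat T=\hat\Lambda/(g_1,\dots,g_{\ell_0})$, where the differentials $dg_j$ at the origin are independent. Then $\hat C$ is a sum of copies of the Koszul complex $\bigwedge^*\hat\Lambda^{\ell_0}$, starting in degree $q_0$. Its differential is $\sum_jg_j\,\mathbf e_j\wedge(-)$.

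A vector $\xi\in E^s$ defines a map $\hat\Lambda\to E[\varepsilon]/(\varepsilon^2)$, and hence a connecting homomorphism of degree one on $H^*(\hat C\otimes E)$. On the Koszul complex this is
$$\sum_jdg_j(\xi)\,\mathbf e_j\wedge(-).$$
These operators define an action of $\bigwedge^*(E^s/\mathfrak t)=\bigwedge^*Z^\vee$ which is free on the lowest degree.

It remains to identify them. For the $i$th coordinate vector, the corresponding specialization of $C_N$ modulo $p^m$ twists the coefficients on $X_{K_0(Q_N)}$ by $1\pm\varepsilon\alpha_{i,N}$. The sign depends only on conventions. The connecting map is therefore cup product with $\pm\langle\alpha_{i,N}\rangle$. This commutes with the maps of Lemma 5 at the other places, so that lemma identifies it with $\pm\partial_{x_{i,N}}$. Passing to the limit proves the proposition. ∎

### End of the proof

Suppose two complete systems have disjoint residue characteristics for every $N$. Their union is a complete system. Its action agrees with the actions of both, because the members of each span $Z^\vee$. By Lemma 4, any two complete systems can be compared in this way with a third. So the action is independent of the system.

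In any convergent sequence of data, $\alpha_N$ is a scalar multiple of a surjection onto $\mathbb Z/p^N$. The scalars have a limit in $\mathcal O$, and both $\partial_x$ and $[x]$ are linear in $\alpha$. By Lemma 4, the sequence formed with these surjections belongs to a complete system. This proves reciprocity. The limits of convergent sequences span $Z^\vee$, which gives uniqueness. Parts (1) and (2) follow.

For (3), the operators just constructed lie in the image of $\mathbb T^{\rm der}\otimes E$. Conversely, let $t=\varprojlim t_m\in\mathbb T^{\rm der}$ have degree $i$. Each $t_m$ involves finitely many places outside $S$, and operators at distinct places commute in the graded sense.

By Theorem 2 and Chebotarev, the idempotent of $\mathfrak m$ and the spherical action on its summand can be expressed, modulo $p^m$, without using those places. So $t$ preserves $H_\pi$. Choosing a complete system whose places tend to infinity shows that $t$ graded-commutes with $Z^\vee$. It also commutes with the Hecke operators at $S$.

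The space $H^{q_0}_\pi$ is an absolutely simple module for the Hecke algebra at $S$. By (2) and Schur's lemma, $t$ agrees on $H^{q_0}_\pi$ with an element of $\bigwedge^iZ^\vee$. Since both graded-commute with $Z^\vee$, they agree on all of $H_\pi$. ∎

## References

- **[AC]** L. A'Campo, *Rigidity of automorphic Galois representations over CM fields*, arXiv:2202.14022.
- **[ACC]** P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, *Potential automorphy over CM fields*, Ann. of Math. 197 (2023).
- **[AHTW1]** L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, *Local-global compatibility of automorphic Galois representations over CM fields at $p$*, arXiv:2607.11763.
- **[AHTW2]** The same authors, *Adjoint Bloch–Kato Selmer groups of regular algebraic automorphic Galois representations*, arXiv:2607.11769.
- **[BK]** S. Bloch, K. Kato, *$L$-functions and Tamagawa numbers of motives*, The Grothendieck Festschrift I (1990).
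- **[CG]** F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).
- **[CGH]** A. Caraiani, D. Gulotta, C.-Y. Hsu, C. Johansson, L. Mocz, E. Reinecke, S.-C. Shih, *Shimura varieties at level $\Gamma_1(p^\infty)$ and Galois representations*, Compos. Math. 156 (2020).
- **[Ch]** G. Chenevier, *The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, LMS Lecture Notes 414 (2014).
- **[CN]** A. Caraiani, J. Newton, *On the modularity of elliptic curves over imaginary quadratic fields*, arXiv:2301.10509.
- **[CS]** A. Caraiani, P. Scholze, *On the generic part of the cohomology of non-compact unitary Shimura varieties*, Ann. of Math. 199 (2024).
- **[FPR]** J.-M. Fontaine, B. Perrin-Riou, *Autour des conjectures de Bloch et Kato*, Proc. Sympos. Pure Math. 55 (1994).
- **[GV]** S. Galatius, A. Venkatesh, *Derived Galois deformation rings*, Adv. Math. 327 (2018).
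- **[He]** B. Hevesi, *Ordinary parts and local-global compatibility at $\ell=p$*, arXiv:2311.13514.
- **[HLTT]** M. Harris, K.-W. Lan, R. Taylor, J. Thorne, *On the rigid cohomology of certain Shimura varieties*, Res. Math. Sci. 3 (2016).
- **[Li]** T. Liu, *Torsion $p$-adic Galois representations and a conjecture of Fontaine*, Ann. Sci. École Norm. Sup. 40 (2007).
- **[Mo]** D. Molin, *On derived Galois deformation rings in characteristic 0 and a conjecture of Venkatesh*, arXiv:2611.28988.
- **[NT]** J. Newton, J. Thorne, *Torsion Galois representations over CM fields and Hecke algebras in the derived category*, Forum Math. Sigma 4 (2016).
- **[Sch]** P. Scholze, *On torsion in the cohomology of locally symmetric varieties*, Ann. of Math. 182 (2015).
- **[V]** A. Venkatesh, *Derived Hecke algebra and cohomology of arithmetic groups*, Forum Math. Pi 7 (2019).
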